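# Voisin's conjecture on zero-cycles holds for all elliptic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Voisin conjectured that on a smooth complex projective surface $X$, the alternating product of $n$ zero-cycles in the Albanese kernel vanishes on $X^n$ whenever $n>p_g(X)$. We prove this for every surface with a genus one fibration. We deduce that $z\times z'=z'\times z$ for degree zero $0$-cycles on every K3 surface of Picard number at least $5$, on every minimal surface with $p_g=K^2=1$, and on every Todorov surface.

## 1. Introduction

We work over $\mathbb C$. For a smooth projective surface $X$, let $T(X)\subset CH_0(X)$ be the group of degree zero cycles with trivial Albanese image. Put
$$z_1\wedge\dots\wedge z_n=\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)\,z_{\sigma(1)}\times\dots\times z_{\sigma(n)}\in CH_0(X^n).$$
Say that $X$ satisfies $(V_n)$ if this cycle vanishes for all $z_1,\dots,z_n\in T(X)$.

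**Conjecture** (Voisin [Vo1]). *$X$ satisfies $(V_n)$ for all $n>p_g(X)$.*

For $p_g=0$ this is Bloch's conjecture. For $p_g=1$ and $q=0$ it says that $z\times z'=z'\times z$ for all $0$-cycles $z,z'$ of degree zero.

### Previous results

Bloch, Kas and Lieberman [BKL] proved the case $p_g=0$ for surfaces not of general type. A proof for all surfaces with $p_g=0$ has been announced in [OA1]. For $p_g>0$, the results I know of concern special families.

* Voisin [Vo1] treated Kummer surfaces and double planes branched along two cubics. For abelian surfaces see [Vo3, Example 4.40].
* The main theorem of Laterveer [La1] covers Kunev surfaces, K3 surfaces with a Shioda–Inose structure, and double planes branched along a conic and a quartic or along six lines. It also covers $\rho$-maximal surfaces with $p_g=1$, $q=0$ and finite-dimensional motive. Its K3 families have dimension at most $11$ and Picard number at least $9$.
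* Laterveer [La2] and Zangani [Za] treated further families of Todorov surfaces. More examples, some with $p_g>1$, are in [La3, La4].
* Bolognesi and Laterveer [BL] treated a $9$-dimensional family of K3 surfaces of generic Picard number $2$. These are triple covers of a quadric, and so have genus one fibrations.

One route for K3 surfaces goes through finite-dimensional motives and the Kuga–Satake correspondence [La1, Vo2]. A recent manuscript claiming that this correspondence is always algebraic [OA2] was withdrawn. We use neither this route nor [OA1].

### New results

**Theorem A.** *Let $X$ be a smooth projective surface with a morphism to a curve whose general fibre is a connected curve of genus one. Then $X$ satisfies $(V_n)$ for all $n>p_g(X)$.*

There is no restriction on $p_g$, on the base curve or on the singular fibres, and no section is required.

**Theorem B.** *The identity $z\times z'=z'\times z$ holds in $CH_0(X\times X)$ for all $0$-cycles $z,z'$ of degree zero, if $X$ is:*

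1. *a K3 surface whose Néron–Severi lattice contains a nonzero isotropic vector, in particular any projective K3 surface of Picard number at least $5$;*
2. *a surface of Kodaira dimension one with $p_g=1$ and $q=0$;*
3. *a minimal surface of general type with $p_g=K^2=1$;*
4. *a Todorov surface.*

Part (1) covers countably many $18$-dimensional families, including all the K3 surfaces listed above. Parts (3) and (4) each contain the Kunev surfaces, and they answer the two questions posed at the end of [La1].

**Corollary C.**

1. *Voisin's conjecture holds for every surface not of general type, except possibly those birational to a K3 surface with no genus one fibration.*
2. *Every projective K3 surface satisfies $(V_n)$ for all sufficiently large $n$.*
3. *For $X$ as in Theorem A or B and $n>p_g(X)$, the subspace $\bigwedge^nH^2(X,\mathbb Q)\subset H^{2n}(X^n,\mathbb Q)$ is supported on a divisor, as the generalized Hodge conjecture predicts.*

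We do not prove $(V_2)$ for K3 surfaces without a genus one fibration. These have Picard number at most $4$.

### Method and credits

We attach a $2\times2$ polynomial matrix to each point of a fourfold cover of the elliptic surface. The alternating product of $n$ cycles turns out to depend only on the product of the $n$ matrices, together with some symmetric data. Over a linear system on the base curve, this reduces the problem to weighted complete intersections of small degree. There a count of parameters produces the required rational equivalences.

Several ingredients come from elsewhere.

* The case $n=2$ was suggested by the Inose surface of two elliptic curves [Sh]. The general construction was suggested by the description of rigid local systems through Hecke modifications [HNY].
* Refactorization of matrix polynomials is familiar from Yang–Baxter maps [Ve]. The coordinates in Lemma 4.2 are of Jacobi–Mumford type [Mu2].
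* Restricting to linear systems in a symmetric product follows Schoen [Sc].
* Section 3 adapts Roitman's lines of maximal contact [Ro1].
* Section 6 uses Recillas' trigonal construction [Re] and Voisin's spreading method [Vo2].

## 2. Preliminaries

The Albanese kernel of $X^n$ is torsion-free [Ro2]. We may therefore work with $A_0(V)=CH_0(V)\otimes\mathbb C$, and from now on $T(X)$ has complex coefficients. We use three formal observations.

* The cycle $z_1\wedge\dots\wedge z_n$ is the image of $z_1\times\dots\times z_n$ under $\sum\operatorname{sgn}(\sigma)\sigma_*$.
* $(V_n)$ implies $(V_{n+1})$.
* If a correspondence maps $T(X')$ onto $T(X)$, then $(V_n)$ for $X'$ implies $(V_n)$ for $X$.

### 2.1. Families of zero-cycles

Let $V$ be smooth projective and $U$ smooth quasi-projective. A *family* on $U$ is a map $U(\mathbb C)\to A_0(V)$ of the form $u\mapsto\Gamma|_{\{u\}\times V}$, with $\Gamma\in CH^{\dim V}(U\times V)\otimes\mathbb C$.

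**(F1)** Families are preserved by linear combinations, exterior products, correspondences on $V$, pullbacks, and traces along finite étale maps. In particular, a family that is constant on the fibres of a finite étale cover descends.

**(F2)** A family on a dense open subset of $U$ extends uniquely to $U$. If $U$ is projective, it induces a linear map $A_0(U)\to A_0(V)$. In particular, a family on a rational variety is constant.

For existence in (F2), take the closure of $\Gamma$. For uniqueness, note that any point of a smooth compactification is rationally equivalent to a cycle on any given dense open subset.

**(F3)** Let $\mathcal C\to S$ be a smooth projective family of genus one curves. A family $\kappa$ on $\mathcal C$ induces a family on $\operatorname{Pic}^0(\mathcal C/S)$, additive on each fibre.

Indeed, take a relative divisor $H$ of degree $k>0$. The map $P\mapsto kP-H$ is finite étale onto $\operatorname{Pic}^0$. The induced map pulls back to the family $k\kappa(P)-\kappa(H)$, so (F1) applies.

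### 2.2. Reduction to the Jacobian

We follow [BKL]. Let $X\to C$ be as in Theorem A, with relatively minimal Jacobian $f\colon J\to C$. A multisection $H$ of degree $k$ gives a dominant rational map $X\dashrightarrow J$, namely $P\mapsto kP-H$ on each fibre. Hence $p_g(J)\le p_g(X)$.

By (F2) and (F3), the natural maps $\operatorname{Pic}^0(X_s)\to A_0(X)$ come from a correspondence $A_0(J)\to A_0(X)$. The composite $A_0(X)\to A_0(J)\to A_0(X)$ is multiplication by $k$ on $\ker(A_0(X)\to A_0(C))$. This kernel contains $T(X)$, and correspondences preserve Albanese kernels. So $T(J)\to T(X)$ is surjective.

It therefore suffices to prove $(V_n)$ for $J$, with $n=p_g(J)+1$.

### 2.3. Set-up

Let $g$ be the genus of $C$ and $s\mapsto O_s$ the zero section. Write the Weierstrass equation as
$$y^2=x^3-3ax+2b,\qquad a\in H^0(C,L^4),\quad b\in H^0(C,L^6).$$
Put $\chi=\deg L\ge0$. Then $p_g(J)=h^0(K_C\otimes L)$. The singular fibres lie over the zeros of $a^3-b^2$, and $j=1728\,a^3/(a^3-b^2)$. We define a family $\alpha\colon J\to A_0(J)$ in each of three cases.

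* **(I)** $\chi\ge1$. Then $n=g+\chi$. Put $\alpha(P)=[P]-[O_{f(P)}]$, and choose $s_0\in C$ with singular fibre.
* **(II)** $L$ is trivial. Then $J=E\times C$ and $n=g+1$. Choose any $s_0\in C$, and put $\alpha(P,s)=([P]-[O])\times([s]-[s_0])$.
* **(III)** $\chi=0$ and $L$ is nontrivial. Then $n=g$. Define $\alpha$ as in (I).

In all cases $\alpha$ is additive on smooth fibres, and the span of its values contains $T(J)$. In cases (I) and (II), $\alpha$ vanishes on $f^{-1}(s_0)$. In case (I) this holds because that fibre is a connected union of rational curves. We must prove
$$\alpha(P_1)\wedge\dots\wedge\alpha(P_n)=0\qquad(P_i\in J).\tag{1}$$

Fix a dense open $C^\circ\subset C$ over which the fibres are smooth and $L$ is trivialized. Sections of $L^k$ become functions on $C^\circ$. For a divisor $e=s_1+\dots+s_n$ on $C^\circ$, write $\sigma_e=\prod_i\sigma(s_i)$.

In cases (I) and (II), every complete linear system $\Pi\subset C^{(n)}$ is a projective space of dimension
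$$N\ge n-g=\max(\chi,1).$$
The bundle $L^{\boxtimes n}$ descends to $C^{(n)}$ and restricts to $\mathcal O(\chi)$ on $\Pi$. Indeed, for $c\in C$ the divisor $c+C^{(n-1)}$ restricts to the hyperplane class.

Suppose $\Pi$ contains a divisor supported on $C^\circ$, and fix an affine chart $\mathbb A^N\subset\Pi$. Comparing trivializations gives a nonzero rational function $\theta$ on $\Pi$ such that
$$\theta^k\sigma_e\ \text{ is a polynomial on }\mathbb A^N\text{ of degree}\le k\chi\quad\text{for every }\sigma\in H^0(C,L^k).\tag{2}$$

## 3. A vanishing result

In this section we are in case (I) or (II). Let $U$ be a smooth variety with a morphism $e\colon U\to C^{(n)}$. Call a family $\psi\colon U\to A_0(J^n)$ *admissible* if its pullback along some dominant generically finite map $U'\to U$ is a linear combination of families
$$\alpha(P_1)\wedge\dots\wedge\alpha(P_n),$$
where the $P_i\colon U'\to J$ are morphisms with $\sum_i f(P_i)=e$.

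**Proposition 3.1.** *Let $\mathbb A^N\subset\Pi$ be an affine chart and $m\ge0$. Let $A,B,D_1,\dots,D_m$ be polynomials on $\mathbb A^N$ with $\deg A\le4\chi$, $\deg B\le6\chi$, $\deg D_i\le12\chi$ and $D_i\ne0$. If $m=0$, assume $4A^3+27B^2\ne0$. Let $Y$ be the irreducible variety*
$$y^2=x^3+A(e)x+B(e)+\sum_{i=1}^m(w_i+w_i'),\qquad w_iw_i'=D_i(e)\ne0 .$$
*If an admissible family $\psi$ on a dense open subset of $Y$ is odd under $y\mapsto-y$, then $\psi=0$.*

*Proof.* Choose a smooth dense open $U\subset Y$, stable under $y\mapsto -y$, with these properties: $\psi$ is defined on $U$, we have $y\neq0$, the cubic in $x$ has distinct roots, and the cover $U'\to U$ is finite étale.

Fix $p\in U$. Consider tuples of polynomials
$$\gamma(\tau)=\bigl(e(\tau),x(\tau),y(\tau),w_i(\tau),w'_i(\tau)\bigr),\qquad\gamma(0)=p,$$
of degrees at most $1,\,2\chi,\,3\chi,\,6\chi,\,6\chi$ respectively. We claim that there are a nonconstant $\gamma$ and a constant $c$ such that, identically in $\tau$,
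$$w_iw_i'=D_i(e),\qquad y^2-c\,\tau^{6\chi}=x^3+A(e)x+B(e)+\sum_i(w_i+w_i').\tag{3}$$

If $\chi=0$, take $c=0$, take $e$ nonconstant, and keep the other coordinates constant.

If $\chi\ge1$, the tuples $\gamma$ form an affine space of dimension $N+5\chi+12\chi m$. The constant terms in (3) already agree. The first $m$ identities therefore impose $12\chi m$ equations. The last imposes $6\chi-1$ equations, on the coefficients of $\tau,\dots,\tau^{6\chi-1}$. The constant tuple is a solution. By Krull's theorem the solution set has dimension at least $N-\chi+1\ge1$, which proves the claim.

*Suppose $c\ne0$.* Let $\Gamma$ be the smooth projective model of
$$v^2=y(\tau)^2-c\,\tau^{6\chi}.$$
Replacing $y(\tau)$ by $v$ in $\gamma$ gives a rational map $\Gamma\dashrightarrow Y$. It sends the two points $p^\pm=(0,\pm y(0))$ to $p$ and to its image under $y\mapsto-y$. By (F2), $\psi$ pulls back to a family on $\Gamma$.

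On $\Gamma$ we have $(v-y(\tau))(v+y(\tau))=-c\tau^{6\chi}$. So both factors are units where $\tau\ne0,\infty$. Over $\tau=\infty$, both factors become regular after division by $\tau^{3\chi}$, and their product becomes $-c$. Hence
$$\operatorname{div}\frac{v-y(\tau)}{v+y(\tau)}=6\chi\,(p^+-p^-).$$
Thus $\psi(p^+)=\psi(p^-)$. Since $\psi$ is odd, $\psi(p)=0$.

*Suppose $c=0$.* Then $\gamma$ defines a nonconstant rational curve on $Y$ through $p$. By (F2), $\psi$ takes the constant value $\psi(p)$ on it.

The component $e(\tau)$ is nonconstant. Otherwise each $w_iw_i'$ would be a nonzero constant, so the polynomials $w_i,w_i'$ would be constant. Then $(x(\tau),y(\tau))$ would lie on a fixed smooth cubic curve, and would be constant too.

Choose a curve in $U'$ dominating our rational curve, and let $\Gamma$ be its smooth projective model. The maps $P_i$ in the definition of admissibility extend to morphisms $\Gamma\to J$. By (F2), the resulting linear combination of wedge products equals $\psi(p)$ at every point of $\Gamma$.

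Since $e$ is nonconstant, there is a point of $\Gamma$ at which the divisor $e$ contains $s_0$. At that point every wedge product has a factor $\alpha(P_i)$ with $f(P_i)=s_0$, and this factor is zero. Hence $\psi(p)=0$. ∎

## 4. Proof of Theorem A when $j$ is nonconstant

We are in case (I). If $n=1$, then $g=0$ and $\chi=1$, so $J$ is rational and there is nothing to prove. Assume $n\ge2$, and shrink $C^\circ$ so that $ab$ does not vanish on it. The constructions of §§4.1–4.4 make sense for every $n\ge2$.

### 4.1. A cover of $J$

Define
$$\tilde J=\{(s,\eta,\zeta)\in C^\circ\times\mathbb G_m^2:\ \zeta^2+b^2\zeta^{-2}=\eta^3+a^3\eta^{-3}\}.$$
For fixed $s$, the two sides define Galois covers $\mathbb G_m\to\mathbb A^1$. Their branch loci $\{\pm2b\}$ and $\{\pm2a^{3/2}\}$ are disjoint. Since $\mathbb A^1$ is simply connected, their fibre product is smooth and irreducible. So $\tilde J$ is a smooth irreducible surface.

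The formulas
$$x=\eta+a/\eta,\qquad y=\zeta+b/\zeta\tag{4}$$
give $x^3-3ax=\eta^3+a^3\eta^{-3}$ and $y^2-2b=\zeta^2+b^2\zeta^{-2}$. They therefore define a dominant map $\nu\colon\tilde J\to J$. It is invariant under the group $H=\{h_1,h_5,h_7,h_{11}\}$, where
$$h_1=\mathrm{id},\qquad h_5\colon\eta\mapsto a/\eta,\qquad h_7\colon\zeta\mapsto b/\zeta,\qquad h_{11}=h_5h_7.$$
The group $\mu_{12}$ acts on $\tilde J$ by $\lambda(\eta,\zeta)=(\lambda^2\eta,\lambda^3\zeta)$, and $h_k\lambda=\lambda^kh_k$.

Say that a family $\beta$ has *weight* $k\in\mathbb Z/12$ if $\beta(\lambda P)=\lambda^k\beta(P)$. If $\beta$ has weight $l$, then $\beta\circ h_k$ has weight $kl$.

Decompose $\alpha\circ\nu$ into weight components. The element $-1\in\mu_{12}$ changes the sign of $y$, so only odd weights occur. A $\mu_3$-orbit maps to the three points of a fibre on a line $y=\text{const}$, and these sum to zero. So only the weights $1,5,7,11$ occur.

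Let $\beta$ be the component of weight $1$. Since $\alpha\circ\nu$ is $H$-invariant,
$$\alpha\circ\nu=\sum_{h\in H}\beta\circ h .$$
To prove (1), it thus suffices to show that the family
$$\phi(P_1,\dots,P_n)=\beta(P_1)\wedge\dots\wedge\beta(P_n)$$
on $\tilde J^n$ is zero.

### 4.2. Polynomial matrices

Put $m=\lfloor n/2\rfloor$ and $m'=\lfloor(n-1)/2\rfloor$, so that $m+m'=n-1$. Let $R_n$ be the space of matrices over $\mathbb C[t]$ of the form
$$M=\begin{pmatrix}u&tv\\ r&u'\end{pmatrix},\qquad \deg u,\deg u'\le m,\quad\deg v,\deg r\le m',$$
that satisfy $u(1)+v(1)=r(1)+u'(1)$. This condition says that $\binom11$ is an eigenvector of $M(1)$. We use the same definition for $n=1$.

We have $\dim R_n=2n+1$ and $R_kR_l\subset R_{k+l}$. The two functions
$$\varepsilon_0(M)=u(0),\qquad\varepsilon_1(M)=u(1)+v(1)$$
are multiplicative.

For $P=(s,\eta,\zeta)\in\tilde J$, define
$$M_P=\begin{pmatrix}\eta^3&t(\zeta^2-\eta^3)\\ \zeta^2-a^3\eta^{-3}&a^3\eta^{-3}\end{pmatrix}\in R_1 .$$
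The equation of $\tilde J$ is equivalent to $(\zeta^2-\eta^3)(\zeta^2-a^3\eta^{-3})=a^3-b^2$. Hence
$$\det M_P=D_s(t):=(1-t)\,a(s)^3+t\,b(s)^2 .$$
The root of $D_s$ is $j(s)/1728$, which is neither $0$ nor $1$. Moreover
$$\varepsilon_0(M_P)=\eta^3,\qquad\varepsilon_1(M_P)=\zeta^2,\qquad M_{\lambda P}=\lambda^6M_P.$$

**Lemma 4.1.** *Let $z_1,\dots,z_n\in\mathbb C\setminus\{0,1\}$ be distinct. Let $M_i,M_i'\in R_1$ have determinants of degree one vanishing at $z_i$. If $M_1\cdots M_n$ and $M'_1\cdots M'_n$ are proportional, then $M_i$ and $M_i'$ are proportional for every $i$.*

*Proof.* At $t=z_n$ the first $n-1$ factors of each product are invertible. So $M_n(z_n)$ and $M_n'(z_n)$ kill a common nonzero vector $(k_1,k_2)$. An element of $R_1$ kills this vector at $z_n$ exactly when
$$(u,v)=\lambda(z_nk_2,-k_1),\quad(r,u')=\lambda'(k_2,-k_1),\quad\lambda(z_nk_2-k_1)=\lambda'(k_2-k_1)$$
for some scalars $\lambda,\lambda'$. The last equation is nontrivial because $z_n\ne1$, so these elements form a line. Thus $M_n$ and $M_n'$ are proportional. Cancel them and use induction. ∎

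### 4.3. The space of products

Let $C^{(n)}_*$ be the open set of divisors $e=\sum s_i$ on $C^\circ$ for which the $j(s_i)$ are distinct. Put $D_e=\prod D_{s_i}$. Then $D_e(0)=a_e^3$ and $D_e(1)=b_e^2$.

Call $M\in R_n$ *regular* if $r$ has degree exactly $m'$, has simple roots, and is coprime to $t(t-1)\det M$. This is a nonempty open condition, invariant under scaling. Define
$$W_n=\left\{(e,M,\eta,\zeta)\ :\ \begin{array}{l}e\in C^{(n)}_*,\ M\in R_n\text{ regular},\ \det M=D_e,\\ \varepsilon_0(M)=\eta^3,\ \varepsilon_1(M)=\zeta^2\end{array}\right\}.$$

The *nodes* $t_1,\dots,t_m$ of $M$ are the roots of $r$, together with $\infty$ if $n$ is even. In the even case, the value at $\infty$ of a polynomial of degree $\le m$ means its coefficient of $t^m$, and $D_e(\infty)$ means the coefficient of $t^{2m}$ in $D_e$. In both cases $D_e(t_i)\ne0$.

Lagrange interpolation gives nonzero constants $c_0,\dots,c_m$, depending only on the nodes, such that
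$$F(1)=c_0F(0)+\sum_{i=1}^mc_iF(t_i)\qquad(\deg F\le m).$$

**Lemma 4.2.** *Fix $e$ and the nodes. The functions $\eta,\zeta$, $w_i=u(t_i)$ and $w_i'=u'(t_i)$ identify the corresponding locus of $W_n$ with an open subset of the variety*
$$\zeta^2+b_e^2\zeta^{-2}=c_0(\eta^3+a_e^3\eta^{-3})+\sum_{i=1}^mc_i(w_i+w_i'),\qquad w_iw_i'=D_e(t_i).\tag{5}$$
*This variety is irreducible of dimension $m+1$, and $W_n$ is irreducible of dimension $2n$.*

*Proof.* Evaluating $\det M=D_e$ at $t_i$ gives $w_iw_i'=D_e(t_i)$. The eigenvalues of $M(0)$ are $\eta^3$ and $a_e^3\eta^{-3}$. Those of $M(1)$ are $\zeta^2$ and $b_e^2\zeta^{-2}$. Interpolation for $F=\operatorname{tr}M$ gives the first equation of (5).

Conversely, take a solution of (5). The polynomials $u,u'$ are determined by their values at $0,t_1,\dots,t_m$. Restrict to the open set where $u'(1)\ne\zeta^2$. It is nonempty, since on (5) we may replace $\zeta$ by $b_e/\zeta$ without changing $u'$. There $r$ is determined by its roots and by $r(1)=\zeta^2-u'(1)$. Then
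$$v=\frac{uu'-D_e}{t\,r}$$
is a polynomial of degree at most $m'$. By (5), the trace of $M(1)$ is $\zeta^2+b_e^2\zeta^{-2}$, and its determinant is $b_e^2$. So $\zeta^2$ is an eigenvalue:
$$(\zeta^2-u(1))(\zeta^2-u'(1))=v(1)r(1).$$
Hence $u(1)+v(1)=\zeta^2$, and we have constructed the inverse map.

After eliminating the $w_i'$, equation (5) defines a hypersurface in $\mathbb G_m^{m+2}$ of the form
$$w_1^2-\Lambda w_1+D_e(t_1)=0,$$
where $\Lambda$ is a Laurent polynomial in $\eta,\zeta,w_2,\dots,w_m$. If this quadratic factored, its roots would be units of the Laurent ring. Then $\Lambda$ would have at most two terms, whereas it has at least four. So (5) is irreducible.

Now let $e$ and the $m'$ finite nodes vary. We obtain a family of irreducible hypersurfaces over an irreducible base. Its total space is irreducible, of dimension $n+m'+m+1=2n$. An open subset of it maps onto $W_n$ by forgetting the order of the nodes. ∎

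For $P_i=(s_i,\eta_i,\zeta_i)$, define
$$\pi(P_1,\dots,P_n)=\Bigl(\sum s_i,\ M_{P_1}\cdots M_{P_n},\ \prod\eta_i,\ \prod\zeta_i\Bigr).$$

**Lemma 4.3.** *This defines a dominant, generically finite rational map $\pi\colon\tilde J^n\dashrightarrow W_n$. Two tuples with the same image in $W_n$ and the same ordered base points $(s_1,\dots,s_n)$ have the same value of $\beta(P_1)\times\dots\times\beta(P_n)$.*

*Proof.* The class of $M_P$ in $\mathbb P(R_1)=\mathbb P^2$ determines $j(s)$. Since $j$ is nonconstant, it determines $s$, and then $P$, up to finitely many choices. So $\tilde J\to\mathbb P(R_1)$ is dominant.

By Lemma 4.1, multiplication $\mathbb P(R_1)^n\dashrightarrow\mathbb P(R_n)$ is generically finite. Both sides have dimension $2n$, so it is dominant. Hence a general product $M_{P_1}\cdots M_{P_n}$ is regular, and $\pi$ is defined on a dense open set.

Let $(P_i)$ and $(P_i')$ be two tuples as in the statement. Lemma 4.1 and the equality of determinants give $M_{P_i'}=\pm M_{P_i}$. Thus
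$$(\eta_i'/\eta_i)^3=(\zeta_i'/\zeta_i)^2=\pm1,$$
which means that $P_i'=\lambda_iP_i$ for some $\lambda_i\in\mu_{12}$. Comparing $\prod\eta_i$ and $\prod\zeta_i$ gives $\prod\lambda_i=1$. Since $\beta$ has weight $1$, the two products of cycles agree.

This argument also shows that $\pi$ has finite fibres. By Lemma 4.2 it is therefore dominant. ∎

### 4.4. Exchanging two factors

**Lemma 4.4.** *For general $(P,Q)\in\tilde J^2$ lying over $(s,s')$, there is a pair $(P',Q')$ over $(s,s')$ such that*
$$\pi(Q',P')=\pi(P,Q)\quad\text{and}\quad\beta(P')\times\beta(Q')=-\beta(P)\times\beta(Q).$$

*Proof.* Apply §4.3 with $n=2$. The only node is $\infty$, and $c_0=c_1=1$. After ordering the two points of $e$, the space $W_2$ becomes an open subset of the irreducible variety $W'$ with coordinates $(s,s',\eta,\zeta,w,w')$ and equations
$$w+w'=\zeta^2+b_e^2\zeta^{-2}-\eta^3-a_e^3\eta^{-3},\qquad ww'=D_e(\infty).$$
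By Lemma 4.3 and (F1), the family $\beta(P)\times\beta(Q)$ descends to a family $\kappa$ on a dense open subset of $W'$. It is odd in $\zeta$, as one sees by applying $-1\in\mu_{12}$ to $P$.

Let $\iota$ be the involution of $W'$ exchanging $w$ and $w'$. Then $\kappa+\kappa\circ\iota$ is a family in the variables $(s,s',\eta,\zeta)$ alone. For fixed $(s,s')$ it is constant by (F2), because $\mathbb G_m^2$ is rational. It is also odd in $\zeta$, so it vanishes. Thus $\kappa\circ\iota=-\kappa$.

Choose $(P',Q')$ whose image in $W'$ is $\iota$ applied to the image of $(P,Q)$. This gives the second identity.

For the first identity, let $v_P,r_P$ be the entries $v,r$ of $M_P$. The coefficients of $t$ in the diagonal entries of $M_PM_Q$ are
$$w=v_Pr_Q,\qquad w'=r_Pv_Q.$$
So reversing the order of the factors exchanges $w$ and $w'$. Hence $(Q',P')$ and $(P,Q)$ have the same coordinates $(e,\eta,\zeta,w,w')$. By Lemma 4.2 they have the same image in $W_2$. ∎

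**Proposition 4.5.** *There is a family $\psi$ on a dense open subset of $W_n$ such that $\phi=\psi\circ\pi$.*

*Proof.* Take a general point of $W_n$. All its preimages are general points of $\tilde J^n$, so Lemma 4.4 applies to any two adjacent entries of any preimage.

Replace $(P_i,P_{i+1})=(P,Q)$ by $(Q',P')$. This gives another preimage, with $s_i$ and $s_{i+1}$ exchanged. The value of $\phi$ is unchanged, because the sign in Lemma 4.4 cancels the sign of the transposition.

By repeating this step we can reach any ordering of the $s_i$. Two preimages with the same ordering have the same value of $\phi$, by Lemma 4.3. So $\phi$ is constant on general fibres of $\pi$, and (F1) applies. ∎

### 4.5. End of the proof

Now take $n=p_g(J)+1$. Fix a general point of $W_n$. Let $t_1,\dots,t_m$ be its nodes, and let $\Pi$ be the complete linear system containing its divisor $e$.

Let $\tilde Y$ be the variety defined by (5) with these nodes, where $e$ ranges over the open subset of $\Pi\cap C^{(n)}_*$ on which all $D_e(t_i)\neq0$. By Lemma 4.2, $\tilde Y$ is irreducible, and $\psi$ restricts to a family on a dense open subset of it. By generic smoothness, our point is a smooth point of $\tilde Y$. It is enough to show that this restriction is zero.

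The group $\mu_{12}$ acts on $\tilde Y$ by
$$\lambda(\eta,\zeta,w_i,w_i')=(\lambda^2\eta,\lambda^3\zeta,\lambda^6w_i,\lambda^6w_i').$$
This corresponds to replacing $P_1$ by $\lambda P_1$, so $\psi$ has weight $1$. The group $H$ acts on $\tilde Y$ through $\eta\mapsto a_e/\eta$ and $\zeta\mapsto b_e/\zeta$, and again $h_k\lambda=\lambda^kh_k$. Put
$$\bar\psi=\sum_{h\in H}\psi\circ h.$$
The four summands have the distinct weights $1,5,7,11$. So $\bar\psi=0$ implies $\psi=0$.

By the substitution (4), with $a_e,b_e$ in place of $a,b$, the family $\bar\psi$ descends to a dense open subset of
$$y^2=c_0(x^3-3a_ex)+2b_e+\sum_ic_i(w_i+w_i'),\qquad w_iw_i'=D_e(t_i).$$
It is odd in $y$, because all four weights are odd. It is admissible, because $\beta$ is a linear combination of the families $\alpha\circ\nu\circ\lambda$, and $H$ preserves $e$.

Each $D_e(t_i)$ has the form $\sigma_e$ for a section $\sigma$ of $L^{12}$. Explicitly, $\sigma=(1-t_i)a^3+t_ib^2$, or $\sigma=b^2-a^3$ if $t_i=\infty$. Rescale $x,y,w_i,w_i'$ by $\theta^2,\theta^3,\theta^6,\theta^6$, and absorb the nonzero constants $c_i$ into the coordinates. By (2), we obtain a variety of the form in Proposition 3.1.

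Hence $\bar\psi=0$. It follows that $\psi=0$ and $\phi=0$, which proves (1). ∎

## 5. Proof of Theorem A when $j$ is constant

Let $E\colon y^2=x^3-3a_0x+2b_0$ be isomorphic to the smooth fibres. Write $\operatorname{Aut}(E,O)=\mu_k$, acting by $\epsilon(x,y)=(\epsilon^2x,\epsilon^3y)$. The possibly disconnected curve
$$C'=\{(s,\lambda):a(s)=a_0\lambda^4,\ b(s)=b_0\lambda^6\}$$
is a $\mu_k$-torsor over $C^\circ$. For $c=(s,\lambda)\in C'$ and $P=(x,y)\in E$, let $\alpha(c,P)$ be the value of $\alpha$ at $(s,\lambda^2x,\lambda^3y)$. Then $\alpha(\epsilon c,P)=\alpha(c,\epsilon P)$. We must show that
$$\phi=\alpha(c_1,P_1)\wedge\dots\wedge\alpha(c_n,P_n)$$
vanishes.

Write $\{P\}=[P]-[O]$. In $A_0(E\times E)$ we have
$$\{P\}\times\{Q\}=-\{Q\}\times\{P\},\qquad\{\epsilon P\}\times\{Q\}=\{P\}\times\{\epsilon Q\}.\tag{6}$$
The first identity holds because $\{P\}\times\{Q\}+\{Q\}\times\{P\}$ is pulled back from the Albanese kernel of the ruled surface $E^{(2)}$, which is zero. For the second, apply $(\epsilon\times1)_*$ to the first, and then use the first again.

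For fixed $(c_i)$, the cycle $\phi$ is the image of $\{P_1\}\times\dots\times\{P_n\}$ under a correspondence. So (6) has two consequences:

* for fixed $(P_i)$, the value of $\phi$ is symmetric in $c_1,\dots,c_n$;
* replacing any $c_i$ by $\epsilon c_i$ has the same effect as replacing $P_1$ by $\epsilon P_1$.

Fix $P_2,\dots,P_n$.

*Cases (I) and (II).* Restrict $e=\sum s_i$ to the linear system $\Pi$ through a general divisor, and put $\ell=\theta\prod\lambda_i$. By the two properties above, $\phi$ depends only on the point $(e,\ell^2x(P_1),\ell^3y(P_1))$ of the variety
$$y^2=x^3-3a_0\ell^4x+2b_0\ell^6 .$$
Here $a_0\ell^4$ is a constant multiple of $\theta^4a_e$, and $b_0\ell^6$ is a constant multiple of $\theta^6b_e$. By (2) these are polynomials of degrees at most $4\chi$ and $6\chi$. The descended family is admissible and odd in $y$. Proposition 3.1 with $m=0$ gives $\phi=0$.

*Case (III).* All fibres are smooth, so $C'$ extends to an étale $\mu_k$-torsor over $C$. This torsor is nontrivial, since $J$ is not a product. It is the pullback, under an Abel–Jacobi map, of a nontrivial extension $G$ of $\operatorname{Jac}(C)$ by $\mu_k$.

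Since $n=g$, the map $C^{(n)}\to\operatorname{Jac}(C)$ is birational. By the two properties above, $\phi$ descends along the sum map $C'^{\,n}\to G$ to a family on $G\times E$. This family satisfies $\phi(\epsilon\xi,P_1)=\phi(\xi,\epsilon P_1)$.

As the extension is nontrivial, some $\epsilon\ne1$ lies in the identity component of $G$, which is an abelian variety. Translation by a torsion point acts trivially on $A_0$ of an abelian variety, because multiplication by a nonzero integer acts bijectively on $A_0$ [Be]. Thus $\phi(\xi,(1-\epsilon)P_1)=0$. The endomorphism $1-\epsilon$ of $E$ is surjective, so $\phi=0$.

This completes the proof of Theorem A. ∎

## 6. Proofs of Theorem B and Corollary C

Part (2) of Theorem B is a special case of Theorem A. So is part (1). Indeed, a projective K3 surface has a genus one fibration if its Néron–Severi lattice contains a nonzero isotropic vector, and this always happens for Picard number at least $5$ [Hu, Ch. 11, §1].

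For parts (3) and (4) we use two standard facts.

**(S1)** If $X\to\bar X$ resolves rational double points, then $A_0(X^k)\to A_0(\bar X^k)$ is an isomorphism. Indeed, the fibres of $X^k\to\bar X^k$ are connected by rational curves, and every curve in $\bar X^k$ is dominated by a curve in $X^k$. So lifting points defines an inverse.

**(S2)** Consider a flat projective family of surfaces over a smooth irreducible base. A fixed identity in $A_0$ of a power of the fibre, valid for all tuples of points on general fibres, is valid on every fibre. To see this, extend a given tuple to sections over a smooth curve meeting the general locus, and specialize [Fu, §20.3].

### 6.1. Surfaces with $p_g=K^2=1$

Such a surface has $q=0$, and its canonical model is a complete intersection of two sextics in $\mathbb P(1,2,2,3,3)$ [Ca]. By (S1) and (S2), we may assume that the sextics are general.

Set the weight one coordinate equal to $1$. Diagonalize the quadratic parts in the weight three coordinates $z_1,z_2$, and complete squares. After an affine change of the weight two coordinates $y=(y_1,y_2)$, the equations are
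$$F_1=z_1^2+2y_1z_2+g_1(y)=0,\qquad F_2=z_2^2+2y_2z_1+g_2(y)=0,$$
with $g_1,g_2$ general cubic polynomials. Put
$$\Lambda_r=z_1-r^2y_2+rz_2-y_1/r,\qquad G_s=g_1-sg_2-s^2y_2^2+s^{-1}y_1^2 .$$
Direct expansion gives
$$F_1-r^2F_2=\Lambda_r\Lambda_{-r}+G_{r^2}(y).$$

For general $y$, the fibre of $X$ over $y$ consists of the four base points of a pencil of conics in the $z$-plane. The six lines joining these points are the lines $\Lambda_r=0$ with $G_{r^2}(y)=0$. On a dense open subset of the surface $\{G_{r^2}(y)=0\}$, define the family
$$\kappa(r,y)=[P_1]+[P_2]-[P_3]-[P_4]\in A_0(X),$$
where $P_1,P_2$ are the base points on $\Lambda_r=0$, and $P_3,P_4$ are those on $\Lambda_{-r}=0$. It is odd in $r$.

Summing $\kappa$ over the three lines through $P_1$ gives $4[P_1]-\sum_{i=1}^4[P_i]$. The class $\sum[P_i]$ is independent of $y$, by (F2). So the values of $\kappa$ span $T(X)$.

For general $s$, the curve $G_s=0$ is a smooth plane cubic. Its Jacobian is $v^2=u^3+I_4(s)u+I_6(s)$, where $I_4$ and $I_6$ are the classical invariants of degrees $4$ and $6$, suitably normalized. By (F2) and (F3), $\kappa$ induces a family $\kappa'$ on
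$$v^2=u^3+I_4(r^2)u+I_6(r^2),$$
which is odd in $r$ and odd in $v$.

The value of $\kappa$ on a line section $H$ of the cubic depends only on $r$. It is therefore constant and odd, hence zero. Thus $\kappa'(3y-H)=3\kappa(r,y)$, and the values of $\kappa'$ also span $T(X)$.

The family $\kappa'$ is invariant under $(r,v)\mapsto(-r,-v)$. So it descends to the elliptic surface $J\to\mathbb P^1$ given by
$$V^2=U^3+s^2I_4(s)\,U+s^3I_6(s),\qquad (s,U,V)=(r^2,r^2u,r^3v).$$

We now bound the degrees of these coefficients. Homogenize $G_s$ with a variable $y_0$. The invariant $I_k$ is a linear combination of products of $k$ coefficients whose monomials multiply to $(y_0y_1y_2)^k$. So each product contains the coefficient of $y_0y_1^2$ at most $k/2$ times, and likewise that of $y_0y_2^2$. All other coefficients of $G_s$ are polynomials of degree at most one in $s$. Hence the exponents of $s$ in $I_k(s)$ lie between $-k/2$ and $3k/2$.

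It follows that $s^2I_4$ and $s^3I_6$ are polynomials of degrees at most $8$ and $12$. So $J$ is rational, a K3 surface, or a product $E\times\mathbb P^1$.

The descended family vanishes on the zero section. It therefore maps the degree zero part of $A_0(J)$ onto $T(X)$. Since $p_g(X)>0$, the group $A_0(X)$ is not supported on a curve [Mu1, BS]. So $J$ is a K3 surface, and Theorem A for $J$ gives $(V_2)$ for $X$. ∎

### 6.2. Todorov surfaces

A Todorov surface is a minimal surface $X$ of general type with $p_g=1$ and $q=0$, whose bicanonical map factors through an involution with quotient birational to a K3 surface $S$.

We use the following description [Ri, proof of Theorem 1]. The surface $X$ is birational to a double cover of $S$ branched along a reduced curve $D$ with simple singularities. This curve is the disjoint union of a nef and big curve and at least nine $(-2)$-curves.

In particular $\rho(S)\ge10$, so $S$ satisfies $(V_2)$ by part (1). Also $h^0(S,\mathcal O(D))\ge3$. It remains to prove the following statement, which implies that $T(S)\to T(X)$ is surjective.

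**Proposition 6.1.** *The covering involution $\iota$ acts trivially on $A_0(X)$.*

*Proof.* We follow the method of [Vo2], using rational coefficients. Consider the double covers $w^2=\sigma$, where $\sigma\in H^0(S,\mathcal O(D))$ defines a reduced curve with simple singularities. They all have $p_g=1$ and $q=0$.

Over a dense open set $B$ of such $\sigma$, their minimal resolutions form a smooth projective family $\mathcal X\to B$ with an involution $\iota$. By (S1) and (S2), it suffices to treat the fibres of this family, and we may shrink $B$.

Put $Z=\mathcal X\times_B\mathcal X$, with involutions $\iota_1,\iota_2$ acting on the two factors. Let $\bar Z$ be an equivariant smooth projective compactification whose boundary is a divisor.

Two general points $x_1,x_2\in S$ impose independent conditions on $\sigma$. So the general fibre of $Z\to S\times S$ is birational to the affine space
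$$\{(\sigma,w_1,w_2):\sigma(x_i)=w_i^2\}.$$
The involution $\iota_1$ preserves these fibres. Hence it acts trivially on $A_0(\bar Z)$.

The anti-invariant cohomology of a fibre $X_\sigma$ lies in degree $2$ and has type $(1,1)$. On the geometric generic fibre, choose dual bases $(N_i)$ and $(N_i^\vee)$ of the anti-invariant part of $\operatorname{Pic}\otimes\mathbb Q$. The class $\sum N_i\times N_i^\vee$ is Galois invariant. After shrinking $B$, we therefore obtain a cycle
$$\xi=\tfrac12(\Delta-\Gamma_\iota)-\sum N_i\times N_i^\vee\in CH^2(Z)_{\mathbb Q}.$$
It is anti-invariant under both $\iota_1$ and $\iota_2$, and homologically trivial on each fibre.

The part of the cohomology of $X_\sigma\times X_\sigma$ that is anti-invariant under both involutions lies in degree $4$. The Leray spectral sequence then shows that $\xi$ is homologically trivial on $Z$.

The kernel of $H^4(\bar Z)\to H^4(Z)$ is the Gysin image of $H^2$ of a resolution of the boundary [De, 8.2.8]. By semisimplicity of polarized Hodge structures and the Lefschetz $(1,1)$ theorem, $\xi$ extends to a homologically trivial cycle $\bar\xi$ on $\bar Z$.

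Since $\iota_1$ acts trivially on $A_0(\bar Z)$, the cycle $\Delta_{\bar Z}-\Gamma_{\iota_1}$ is supported on $D'\times\bar Z$ for some divisor $D'$ [BS]. So $\bar\xi-\iota_1^*\bar\xi$ is the pushforward of a homologically trivial divisor class on a resolution of $D'$. It is therefore algebraically trivial.

Restricting to a fibre shows that $\xi_\sigma$ is algebraically trivial. Hence it is nilpotent as a correspondence [Voe, Vo1]. But $\xi_\sigma$ acts on $A_0(X_\sigma)$ as the projector $\frac12(1-\iota_*)$, since products of divisors act trivially on zero-cycles. This projector is therefore zero. ∎

This completes the proof of Theorem B.

### 6.3. Proof of Corollary C

(1) Property $(V_n)$ is birationally invariant. Surfaces of negative Kodaira dimension have $T(X)=0$. Abelian surfaces satisfy $(V_2)$ [Vo3, Example 4.40]. Enriques surfaces, bielliptic surfaces and surfaces of Kodaira dimension one have genus one fibrations, so Theorem A applies to them. It also applies to K3 surfaces with such a fibration.

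(2) By the theorem of Bogomolov and Mumford, every projective K3 surface $S$ is dominated by a smooth projective surface $X$ with a genus one fibration [Hu, Ch. 13, §2]. Pushforward $T(X)\to T(S)$ is surjective. So $S$ satisfies $(V_n)$ for all $n>p_g(X)$.

(3) Murre's projector $\pi_2$ lifts the Künneth projector onto $H^2(X)$ and maps $A_0(X)$ into $T(X)$ [Mur]. By $(V_n)$, the correspondence $\sum_\sigma\operatorname{sgn}(\sigma)\,\sigma\circ\pi_2^{\times n}$ kills $A_0(X^n)$. By [BS] it is supported on $D\times X^n$ for some divisor $D\subset X^n$. Its pullback action on cohomology has image $\bigwedge^nH^2(X,\mathbb Q)$, which is therefore supported on $D$. ∎

## References

* [Be] A. Beauville, *Sur l'anneau de Chow d'une variété abélienne*, Math. Ann. 273 (1986).
* [BKL] S. Bloch, A. Kas, D. Lieberman, *Zero cycles on surfaces with $p_g=0$*, Compositio Math. 33 (1976).
* [BS] S. Bloch, V. Srinivas, *Remarks on correspondences and algebraic cycles*, Amer. J. Math. 105 (1983).
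* [BL] M. Bolognesi, R. Laterveer, *A 9-dimensional family of K3 surfaces with finite dimensional motive*, arXiv:2310.11981.
* [Ca] F. Catanese, *Surfaces with $K^2=p_g=1$ and their period mapping*, in Algebraic Geometry (Copenhagen 1978), Springer, 1979.
* [De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
* [Fu] W. Fulton, *Intersection Theory*, Springer, 1984.
* [HNY] J. Heinloth, B. C. Ngô, Z. Yun, *Kloosterman sheaves for reductive groups*, Ann. of Math. 177 (2013).
* [Hu] D. Huybrechts, *Lectures on K3 Surfaces*, Cambridge Univ. Press, 2016.
* [La1] R. Laterveer, *Some results on a conjecture of Voisin for surfaces of geometric genus one*, arXiv:1602.08683.
* [La2] R. Laterveer, *Algebraic cycles and Todorov surfaces*, arXiv:1609.09629.
* [La3] R. Laterveer, *Zero-cycles on self-products of surfaces: some new examples verifying Voisin's conjecture*, arXiv:1808.09116.
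* [La4] R. Laterveer, *Zero-cycles on Garbagnati surfaces*, arXiv:2009.11635.
* [Mu1] D. Mumford, *Rational equivalence of 0-cycles on surfaces*, J. Math. Kyoto Univ. 9 (1969).
* [Mu2] D. Mumford, *Tata Lectures on Theta II*, Birkhäuser, 1984.
* [Mur] J. Murre, *On the motive of an algebraic surface*, J. Reine Angew. Math. 409 (1990).
* [OA1] OpenAI, *Bloch's conjecture for surfaces with $p_g=0$*, preprint, September 2026, github.com/openai/math.
* [OA2] OpenAI, *Algebraicity of Kuga–Satake correspondences for K3 surfaces*, preprint, withdrawn 7 October 2026.
* [Re] S. Recillas, *Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves*, Bol. Soc. Mat. Mexicana 19 (1974).
* [Ri] C. Rito, *A note on Todorov surfaces*, Osaka J. Math. 46 (2009), arXiv:0804.2222.
* [Ro1] A. Roitman, *Rational equivalence of zero-cycles*, Math. USSR-Sb. 18 (1972).
* [Ro2] A. Roitman, *The torsion of the group of 0-cycles modulo rational equivalence*, Ann. of Math. 111 (1980).* [Sc] C. Schoen, *Hodge classes on self-products of a variety with an automorphism*, Compositio Math. 65 (1988).
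* [Sh] T. Shioda, *Kummer sandwich theorem of certain elliptic K3 surfaces*, Proc. Japan Acad. Ser. A 82 (2006).
* [Ve] A. Veselov, *Yang–Baxter maps and integrable dynamics*, Phys. Lett. A 314 (2003).
* [Voe] V. Voevodsky, *A nilpotence theorem for cycles algebraically equivalent to zero*, Int. Math. Res. Notices (1995).
* [Vo1] C. Voisin, *Remarks on zero-cycles of self-products of varieties*, in Moduli of Vector Bundles, Dekker, 1996.
* [Vo2] C. Voisin, *Bloch's conjecture for Catanese and Barlow surfaces*, J. Differential Geom. 97 (2014).
* [Vo3] C. Voisin, *Chow Rings, Decomposition of the Diagonal, and the Topology of Families*, Princeton Univ. Press, 2014.
* [Za] N. Zangani, *Algebraic cycles on Todorov surfaces of type $(2,12)$*, arXiv:1905.10123.
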